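\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pb}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathsf E}
\newcommand{\hMU}{\widehat{MU}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{ithm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{para}[thm]{}
\numberwithin{equation}{section}

\begin{document}

\title{Modular functions of maximal essential dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

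\begin{abstract}
Farb, Kisin and Wolfson found $S_n$-covers of Siegel modular varieties whose essential dimension at $2$ equals that of the general polynomial of degree $n$. By a theorem of Harman, their lower bound cannot achieve this at an odd prime. We construct congruence covers of maximal essential dimension at $p$ for every prime $p$ and every finite group. When the auxiliary level is a prime power, any integral representation can be used; for $S_n$ one gets abelian varieties of dimension $n-1$. The proof deforms twists of superspecial abelian varieties in the characteristic dividing the auxiliary level.

We then allow an arbitrary auxiliary level, at the cost of increasing the dimension. This rests on a topological form of the Karpenko--Merkurjev theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hermite and Klein solved equations of low degree by means of modular functions. It is natural to ask whether, for a given Galois group, modular functions are as complicated as the most general algebraic function with that group. Farb, Kisin and Wolfson \cite{FKW2} posed this question with essential dimension at a prime $p$ as the measure of complexity, and answered it for the symmetric groups at $p=2$. Here we answer it for all finite groups and all primes.

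\medskip\noindent
{\bf Symmetric groups at every prime.}
We work over $\CC$. Let $\A_{g,N}$ be the moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure. Let $M\ge2$ and $N\ge 3$ be coprime. For a subgroup $G\subset \Sp_{2g}(\Z/M)\subset\Sp_{2g}(\Z/MN)$, put $\A_{g,G}=\A_{g,MN}/G$. The {\em auxiliary level} $N$ makes $\A_{g,MN}\to\A_{g,G}$ an unramified $G$-cover. Its essential dimension at $p$ is at most $\ed(G;p)$, the maximum over all $G$-covers.

For $M=p$, it is shown in \cite[Theorem 2]{FKW2} that
\begin{equation}\label{eq:FKW}
\ed(\A_{g,pN}/\A_{g,G};p)\ge \dim_{\F_p} G\cap U(\F_p),
\end{equation}
where $U$ is the unipotent radical of a Siegel parabolic. For $p=2$ and $g=\lceil n/2\rceil-1$ there is an embedding of $S_n$ for which this bound equals $\ed(S_n;2)$ \cite[Theorem 1]{FKW2}. Harman's appendix to that paper shows that for $n\ge5$ and odd $p\le n$ no embedding has this property. The conclusion nevertheless holds at every prime.

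\begin{ithm}\label{it:Sn}
Let $n\ge3$, let $p$ be any prime, and let $N\ge3$ be a power of a prime different from $p$. For $g=n-1$ there is an embedding $S_n\subset \Sp_{2g}(\F_p)$ such that
\[
\ed(\A_{g,pN}/\A_{g,S_n};p)=\lfloor n/p\rfloor=\ed(S_n;p).
\]
Moreover $\ed(\A_{g,pN}/\A_{g,G};p)=\ed(G;p)$ for every subgroup $G\subset S_n$, and in particular for $A_n$.
\end{ithm}

If $p$ is odd and $n\ge4$, the right side of \eqref{eq:FKW} is zero for this embedding. If also $p\nmid n$ and $n\ge7$, then $g$ is the least integer for which $\Sp_{2g}(\F_p)$ contains $S_n$. See Remark~\ref{r:minimal}.

\medskip\noindent
{\bf General finite groups.}
A $\Z[G]$-lattice $W$ of rank $g$ gives a {\em diagonal symplectic representation} $W\oplus W^\vee$ of rank $2g$. Theorem~\ref{it:Sn} is a case of the following.

\begin{ithm}\label{it:lattice}
Let $G$ be a finite group, and let $W$ be a $\Z[G]$-lattice of rank $g$ such that $G$ acts faithfully on $W/MW$. Embed $G$ in $\Sp_{2g}(\Z/M)$ by the diagonal representation. Let $N\ge3$ be a power of a prime $\ell\nmid M$. Then for every prime $p\ne\ell$,
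\[
\ed(\A_{g,MN}/\A_{g,G};p)=\ed(G;p).
\]
\end{ithm}

The regular representation always satisfies the hypothesis. For an extraspecial group of order $p^{1+2a}$, Theorem~\ref{it:lattice} gives the value $p^a$, whereas the bound \eqref{eq:FKW} is at most $a+1$ for any embedding.

\medskip\noindent
{\bf Arbitrary auxiliary level.}
All restrictions on $N$ and $p$ disappear if the representation is taken with high multiplicity. Write $\Z_M=\prod_{r\mid M}\Z_r$, with $r$ running over primes.

\begin{ithm}\label{it:all}
For every finite group $G$ there is an integer $m_0\geq 1$ with the following property. Let $M\ge2$, and let $\rho\colon G\to\Sp_{2h}(\Z_M)$ be injective modulo $M$. Let $m$ be a positive multiple of $m_0$ and let $g\ge m(h+1)$. Embed $G$ in $\Sp_{2g}(\Z/M)$ by the sum of $\rho^{\oplus m}$ and a trivial representation. Then
\[
\ed(\A_{g,MN}/\A_{g,G};p)=\ed(G;p)
\]
for every $N\ge3$ prime to $M$ and every prime $p$.
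\end{ithm}

Thus each finite group has a single embedding in some $\Sp_{2g}(\Z)$ which gives maximal essential dimension for all $M$, $N$ and $p$. We deduce Theorem~\ref{it:all} from a criterion that involves only the equivariant homotopy type of the cover. The notion of {\em $p$-depth} is given in Definition~\ref{d:depth}. For example, a connected $G$-space with $H^i(X;\F_p)=0$ for $0<i\le d$ has $p$-depth at least $d$.

\begin{ithm}\label{it:top}
For every finite group $G$ and prime $p$ there is an integer $d\geq 1$ with the following property. If $G$ acts freely on a smooth connected quasi-projective complex variety $X$ of $p$-depth at least $d$, then $X\to X/G$ has essential dimension $\ed(G;p)$ at $p$.
\end{ithm}

Some questions remain open. We do not know whether Theorem~\ref{it:lattice} holds when $N$ has several prime factors. The integer $m_0$ is large, and we make it explicit only in special cases, which include $S_n$ (Remark~\ref{r:explicit}). Nor do we treat embeddings that fail to lift to $\Z_M$. Some hypothesis on the embedding is needed: for odd $p$ one has $\ed(\Sp_{2g}(\F_p);p)=p^{g-1}$ by Benson's appendix to \cite{BF}, and this usually exceeds $\dim\A_{g,N}$.

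\medskip\noindent
{\bf Methods.}
Earlier lower bounds for congruence covers come either from reduction modulo $p$ \cite{FKW1,FKW2,FS,FKW3} or from fixed points on the toroidal boundary \cite{BF,Chen}. For Theorem~\ref{it:lattice} we reduce modulo $\ell$ instead. Any torsor can be used to twist a superspecial abelian variety in characteristic $\ell$; for the role of twisting in essential dimension see \cite{DR}. We show in \S\ref{s:ss} that every such twist has an ordinary deformation with unipotent monodromy on its $\ell$-torsion. The auxiliary level then costs only an extension of $\ell$-power degree. The first order formula for the Hasse--Witt matrix that we use is classical (cf.\ \cite{No}), and Lemma~\ref{l:spec} is a variant of a specialization theorem of Reichstein--Scavia \cite{RS}.

Theorem~\ref{it:top} is proved in \S\ref{s:top}. The choice of characters in \ref{p:basis}, and the use of $K$-theory to obtain divisibility, follow Karpenko--Merkurjev \cite{KM}. Haution \cite{Ha} recently described $\ed(G;p)$ as the least dimension of a smooth projective faithful $G$-variety with an equivariant Chow class of degree prime to $p$. Proposition~\ref{p:point} gives the same bound from a class that need not be algebraic. The idea of lifting cycle classes to complex cobordism is Totaro's \cite{To}.

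In \S\ref{s:level} we show that Siegel modular varieties have large depth. Lemma~\ref{l:conj} there is an elementary instance of a known principle, that arithmetic groups act trivially on stable or completed cohomology of their congruence subgroups; see Charney \cite{Ch} and Calegari--Emerton \cite{CE}.

\section{Superspecial abelian varieties}\label{s:ss}

\subsection{Essential dimension and valuations}

\begin{para}\label{p:ed}
Let $K_0$ be an algebraically closed field, and let $T$ be a $G$-torsor over an extension $K$ of $K_0$. Then $\ed_{K_0}(T;p)$ is the least transcendence degree over $K_0$ of a field to which $T_{K'}$ descends, as $K'/K$ runs over finite extensions of degree prime to $p$. This number cannot increase when $K$ is enlarged, and it is unchanged by a finite extension of degree prime to $p$. Its maximum over all $K$ and $T$ is $\ed_{K_0}(G;p)$. We omit $K_0$ when it is $\CC$. The essential dimension of a cover is that of its generic fiber.

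We use two known facts.
\begin{enumerate}
\item If $P\subset G$ is a Sylow $p$-subgroup, then $\ed(P;p)=\ed(G;p)$ \cite[Lemma 4.1]{MR}. Also, the essential dimension at $p$ of $X\to X/P$ is at most that of $X\to X/G$ \cite[\S2]{BF}. So Theorems~\ref{it:lattice} and~\ref{it:top} reduce to the case of a $p$-group.
\item If $P$ is a $p$-group and $K_0$ has characteristic different from $p$, then $\ed_{K_0}(P;p)$ is the least dimension of a faithful representation of $P$ over $K_0$ \cite[Theorem 4.1]{KM}. In particular it does not depend on $K_0$.
\end{enumerate}
From now on $P$ denotes a finite $p$-group.
\end{para}

\begin{lemma}\label{l:spec}
Let $K$ be a henselian valued field whose residue field $k$ has characteristic different from $p$. Let $K_0\subset K$ be an algebraically closed subfield, with residue field $k_0$. If $T$ is a $P$-torsor over the valuation ring of $K$, then
\[
\ed_{k_0}(T_k;p)\le\ed_{K_0}(T_K;p).
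\]
\end{lemma}

\begin{proof}
Let $e$ be the right side. An extension of $K$ of degree prime to $p$ has residue degree prime to $p$. So we may assume that $T_K$ descends to a subfield $K_1\supset K_0$ of transcendence degree $e$. Replace $K_1$ by its henselization in $K$. Let $k_1$ be its residue field and $\Lambda$ its value group, and put $a=\dim_{\F_p}\Lambda/p\Lambda$. The value group of $K_0$ is divisible, so Abhyankar's inequality gives
\[
a+\trdeg(k_1/k_0)\le e.
\]

Write $\Pi_L$ for the maximal pro-$p$ quotient of the absolute Galois group of a field $L$. Our fields contain all $p$-power roots of unity. Hence the theory of tame ramification \cite[Ch.~5]{EP} gives $\Pi_{K_1}\cong\Z_p^a\times\Pi_{k_1}$. The first projection consists of the Kummer characters of elements whose values form a basis of $\Lambda/p\Lambda$. For the same reason $\Pi_K\to\Pi_k$ has a section.

Using this section, the homomorphism that classifies $T_k$ factors as
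\[
\Pi_k\to\Pi_K\to\Pi_{K_1}\to(\Z/|P|)^a\times\Pi_{k_1}\to P.
\]
Here $\Pi_k\to\Pi_{k_1}$ is the restriction map. The map $\Pi_k\to(\Z/|P|)^a$ is given by the Kummer characters of some $w_1,\dots,w_a\in k^\times$. So $T_k$ descends to $k_1(w_1,\dots,w_a)$, which has transcendence degree at most $e$ over $k_0$.
\end{proof}

\begin{cor}\label{c:point}
Let $\tilde Z\to Z$ be a $P$-torsor over a smooth connected complex variety, and let $z\in Z(L)$ for a field $L\supset\CC$. Then $\ed(z^*\tilde Z;p)\le\ed(\tilde Z/Z;p)$.
\end{cor}

\begin{proof}
The completed local ring of $Z_L$ at $z$ is $L[[t_1,\dots,t_a]]$, and over it the torsor is constant. This ring embeds in $K=L((t_1))\cdots((t_a))$, and the resulting $K$-point of $Z$ lies over the generic point. Apply Lemma~\ref{l:spec} to $K$, with its henselian valuation of residue field $L$.
\end{proof}

\subsection{Ordinary deformations}

\begin{para}\label{p:HW}
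Let $k$ be an infinite field of characteristic $\ell$, and let $B/k$ be a principally polarized abelian variety of dimension $g$. Put $D=H^1_{\rm dR}(B)$, $\omega=H^0(B,\Omega^1)$ and $H=D/\omega=H^1(B,\OO)$. The polarization puts $\omega$ and $H$ in duality. The Frobenius $D^{(\ell)}\to D$ has kernel $\omega^{(\ell)}$, and it induces the semilinear {\em Hasse--Witt operator} on $H$.

We call $B$ {\em superspecial} if this operator is zero, and we now assume this. Frobenius then induces an isomorphism $H^{(\ell)}\to\omega$, which we regard as a semilinear map $\beta\colon H\to\omega$.

Deformations of the polarized variety $B$ over the dual numbers $k[\epsilon]$ correspond to symmetric maps $\kappa\colon\omega\to H$. The de Rham cohomology of a deformation is $D\otimes k[\epsilon]$, compatibly with Frobenius, and its Hodge filtration is the graph of $\epsilon\kappa$ \cite[Ch.~V]{Me}. Modulo this graph we have $\beta(u)\equiv-\epsilon\kappa\beta(u)$. So the Hasse--Witt operator of the deformation is $-\epsilon\kappa\beta$.
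\end{para}

\begin{prop}\label{p:deform}
There is a principally polarized abelian scheme $\B$ over $k[[t]]$ with special fiber $B$, such that its generic fiber $\B_F$ over $F=k((t))$ is ordinary, and the Galois group of $F$ acts on the \'etale quotient of $\B_F[\ell]$ through an $\ell$-group.
\end{prop}

\begin{proof}
For $u,v\in H$ put $b(u,v)=\langle\beta(u),v\rangle$. This form has an invertible matrix $(b_{ij})$ in any basis. The polynomial $b(u,u)=\sum b_{ij}x_i^\ell x_j$ is nonzero, so there is $u_1\in H$ with $b(u_1,u_1)\ne0$. The kernel of $b(u_1,-)$ is a complement to $ku_1$, and on it $b$ again has invertible matrix. By induction we obtain a basis $u_1,\dots,u_g$ with $b(u_i,u_i)\neq0$ and $b(u_i,u_j)=0$ for $j>i$.

Let $e_1,\dots,e_g$ be the dual basis of $\omega$. Define a symmetric map by $\kappa(e_j)=-b(u_j,u_j)^{-1}u_j$. Then
\[
-\kappa\beta(u_i)=u_i+\sum_{j<i}\frac{b(u_i,u_j)}{b(u_j,u_j)}\,u_j,
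\]
so $-\kappa\beta$ has a unipotent triangular matrix $\Phi_1$.

The deformation space of a principally polarized abelian variety is formally smooth. Hence the deformation given by $\kappa$ extends to $k[[s]]$, and the polarization makes it algebraic. Let $\B$ be its pullback under $s=t^{\ell-1}$. By \ref{p:HW}, the Hasse--Witt matrix of $\B$ in a basis lifting the $u_i$ is
\[
\Phi=t^{\ell-1}\Phi',\qquad \Phi'\equiv\Phi_1 \pmod t.
\]
It is invertible over $F$, so $\B_F$ is ordinary.

The Galois module $H^1_{\text{\'et}}(\B_{\bar F},\F_\ell)$ is dual to the \'etale quotient of $\B_F[\ell]$. By Artin--Schreier theory it is the group of solutions of $v=\Phi v^{(\ell)}$, where $v^{(\ell)}$ is the vector of $\ell$th powers of the coordinates. The substitution $v=t^{-1}w$ turns this equation into $w=\Phi'w^{(\ell)}$, which defines a finite \'etale group scheme over $k[[t]]$. So the Galois action is that on the special fiber $w=\Phi_1w^{(\ell)}$. As $\Phi_1$ is unipotent triangular, this fiber is an iterated extension of constant groups $\F_\ell$.
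\end{proof}

\subsection{Twisting}

\begin{para}
Let $\ell\ne p$ and $k_0=\bar\F_\ell$. Let $\OO_0$ be the ring of Witt vectors of $k_0$. Fix an isomorphism of $\CC$ with an algebraic closure of $\OO_0[1/\ell]$. This gives $\CC$ a valuation with residue field $k_0$, and identifies the roots of unity of order prime to $\ell$ in the two fields.
\end{para}

\begin{thm}\label{t:ss}
Let $A_0$ be a superspecial principally polarized abelian variety of dimension $g$ over $k_0$. Let $P$ act on $A_0$, preserving the polarization. Suppose that $\ell\nmid M$ and that $P$ acts faithfully on $A_0[M]$, so that $P\subset\Sp_{2g}(\Z/M)$. If $N\ge3$ is a power of $\ell$, then
\[
\ed(\A_{g,MN}/\A_{g,P};p)=\ed(P;p).
\]
\end{thm}

\begin{proof}
By \ref{p:ed}(2) there is a $P$-torsor $T$ over a field $k\supset k_0$ with $\ed_{k_0}(T;p)=\ed(P;p)$. Let $B/k$ be the twist of $A_0$ by $T$. It is principally polarized and superspecial, and $B[M]$ is the twist of $A_0[M]$ by $T$. Take $\B$ and $F$ as in Proposition~\ref{p:deform}.

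Let $\OO\supset\OO_0$ be a complete discrete valuation ring with uniformizer $\ell$ and residue field $F$. Again by formal smoothness, $\B_F$ lifts to a principally polarized abelian scheme $A$ over $\OO$. Put $K=\OO\otimes_{\OO_0}\CC$. This is a union of totally ramified extensions of $\OO[1/\ell]$, so it is a henselian valued field with residue field $F$.

The torsor $T_F$ lifts uniquely to $\OO$; write $T_K$ for the resulting torsor over $K$. A finite \'etale scheme over $k[[t]]$ or over $\OO$ is determined by its special fiber. Therefore $A_K[M]$ is the twist of $A_0[M]$ by $T_K$.

Since $\B_F$ is ordinary and the polarization is principal, $A[\ell]$ is an extension of an \'etale group scheme by its Cartier dual. The Galois action on the \'etale part is unipotent by Proposition~\ref{p:deform}. As $K$ contains the $\ell$th roots of unity, the Galois group of $K$ acts on $A_K[\ell]$ through an $\ell$-group. The same is then true of $A_K[N]$.

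Thus $A_K$ acquires a symplectic level $N$ structure over an extension $K'/K$ of $\ell$-power degree. Together with the Galois-stable $P$-orbit of level $M$ structures coming from $A_0$, this defines a point $z\in\A_{g,P}(K')$. The fiber of $\A_{g,MN}$ over $z$ is $T_{K'}$. Two applications of Lemma~\ref{l:spec}, followed by Corollary~\ref{c:point}, give
\begin{align*}
\ed(P;p)=\ed_{k_0}(T;p)&\le\ed_{k_0}(T_F;p)\le\ed(T_K;p)\\
&=\ed(T_{K'};p)\le\ed(\A_{g,MN}/\A_{g,P};p).
\end{align*}
The opposite inequality holds by definition.
\end{proof}

\begin{lemma}\label{l:exist}
Let $W$ be a $\Z[P]$-lattice. There is a superspecial principally polarized abelian variety $A_0/k_0$, with an action of $P$ preserving the polarization, whose $r$-adic Tate module is the symplectic $P$-module $(W\oplus W^\vee)\otimes\Z_r$ for every prime $r\ne\ell$.
\end{lemma}

\begin{proof}
We first find an invariant positive definite symmetric form $b\colon W\times W\to\Z$ with determinant prime to $\ell$. Start with any invariant positive definite form $b_0$. Since $|P|$ is invertible in $\Z_\ell$, the lattice $W\otimes\Z_\ell$ is an orthogonal sum of $P$-stable lattices on each of which $b_0$ is a power of $\ell$ times a unimodular form. Indeed, scale $b_0$ to be nonzero modulo $\ell$, lift a $P$-stable complement of its radical modulo $\ell$ to a $P$-stable summand, and repeat on the orthogonal complement.

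Rescaling the summands gives an invariant unimodular symmetric form over $\Z_\ell$. It is congruent modulo $\ell$ to an invariant symmetric form $b_1$ over $\Z$. Take $b=b_1+\ell^ab_0$ with $a$ large.

Let $E/k_0$ be a supersingular elliptic curve. The form $b$ defines a $P$-invariant polarization of degree $(\det b)^2$ on $E\otimes_\Z W$. Let $W^\#\subset W\otimes\Q$ be the dual lattice for $b$, so that $W\subset W^\#\cong W^\vee$. For $r\ne\ell$ choose a symplectic basis $e_r,f_r$ of $T_rE$. The lattice
\[
(W\otimes\Z_r)e_r\oplus(W^\#\otimes\Z_r)f_r
\]
is $P$-stable and self-dual for the Weil pairing. It contains $T_r(E\otimes W)$, with equality if $r\nmid\det b$. These lattices define an isogeny $E\otimes W\to A_0$ of degree $\det b$, under which the polarization descends to a principal one. The degree is prime to $\ell$, so the isogeny is an isomorphism on $H^1(-,\OO)$. Hence $A_0$ is superspecial.
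\end{proof}

\begin{proof}[Proof of Theorem~\ref{it:lattice}]
By \ref{p:ed}(1) we may replace $G$ by a Sylow $p$-subgroup. Now apply Lemma~\ref{l:exist} and Theorem~\ref{t:ss}.
\end{proof}

\subsection{The groups $S_n$ and $A_n$}

\begin{proof}[Proof of Theorem~\ref{it:Sn}]
Let $W\subset\Z^n$ be the lattice of vectors with coordinate sum zero. For $n\ge3$ the group $S_n$ acts faithfully on $W/pW$. Apply Theorem~\ref{it:lattice} with $M=p$ to any $G\subset S_n$. The equality $\ed(S_n;p)=\lfloor n/p\rfloor$ is due to Meyer--Reichstein \cite[Corollary 4.2]{MR}.
\end{proof}

\begin{rem}\label{r:minimal}
Let $p$ be odd and $n\ge4$. An element of order $p$ in $S_n$ has a Jordan block on $W/pW$ of size $p$ if $n>p$, and of size $p-1$ if $n=p$. Elements of $U(\F_p)$ have blocks of size at most $2$. So the right side of \eqref{eq:FKW} vanishes.

Suppose also that $n\ge7$ and $p\nmid n$. Every simple $\F_p[S_n]$-module is absolutely simple and has a nondegenerate invariant symmetric form \cite[\S11]{Ja}. A simple submodule $D$ of a symplectic module is therefore isotropic. Passing to $D^\perp/D$ and inducting, we see that all composition factors have even multiplicity. A faithful module has a faithful composition factor, and such a factor has dimension at least $n-1$ \cite{Wa}. Hence $S_n\subset\Sp_{2g}(\F_p)$ forces $g\ge n-1$.
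\end{rem}

\section{A topological criterion}\label{s:top}

From now on $H^*$ denotes cohomology with coefficients in $\F_p$. Spaces have the homotopy type of CW complexes, and $Y_{hG}$ denotes the Borel construction of a $G$-space $Y$.

\subsection{Depth}

\begin{defn}\label{d:depth}
A $G$-space $X$ has {\em $p$-depth at least $d$} if there are $G$-maps of nonempty connected $G$-spaces
\[
X_0\to X_1\to\cdots\to X_d=X,
\]
each of which induces zero on $H^i$ for $0<i\le d$.
\end{defn}

\begin{lemma}\label{l:ghost}
Let $Z_0\to\cdots\to Z_d$ be maps of fibrations with connected fibers over a space $B$. Suppose that each induces zero on $H^i$ of the fibers for $0<i\le d$.
\begin{enumerate}
\item If $j\le d$, the restriction to $Z_0$ of any class in $H^j(Z_d)$ comes from $H^j(B)$.
\item Let $\E$ be a spectrum which is an iterated extension of $\lambda$ spectra of the form $\Sigma^iH\F_p$ with $0\le i\le c$. If $\lambda(j+c)\le d$, the restriction to $Z_0$ of any class in $\E^j(Z_d)$ comes from $\E^j(B)$.
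\end{enumerate}
\end{lemma}

\begin{proof}
For a fibration $Z\to B$ with fiber $X$, a class of degree $j$ on $Z$ comes from $B$ exactly when its boundary in the relative group $H^{j+1}(B,Z)$ vanishes. There is a relative Serre spectral sequence
\[
H^a(B;\tilde H^b(X))\Longrightarrow H^{a+b+1}(B,Z).
\]
Since $X$ is connected, it filters $H^{j+1}(B,Z)$ with $j$ graded pieces, indexed by $1\le b\le j$. If $j\le d$, each of the given maps induces zero on these pieces. So any $j$ consecutive maps compose to zero on $H^{j+1}(B,-)$. This proves (1).

It also shows that $j+c$ consecutive maps compose to zero on the relative cohomology in degree $j+1$ for each layer $\Sigma^iH\F_p$ of $\E$. By the long exact sequences and induction on $\lambda$, any $\lambda(j+c)$ consecutive maps compose to zero on $\E^{j+1}(B,-)$. This proves (2).
\end{proof}

\subsection{Cobordism classes and the center}

\begin{para}\label{p:basis}
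Let $C\cong(\Z/p)^s$ be the $p$-torsion subgroup of the center of $P$. It acts on each irreducible complex representation of $P$ by a character. Choose irreducible representations $V_1,\dots,V_s$ successively, so that the character $\chi_i$ of $C$ on $V_i$ is not in the group generated by $\chi_1,\dots,\chi_{i-1}$, and so that $n_i=\dim V_i$ is least subject to this condition.

Every nontrivial normal subgroup of $P$ meets $C$ nontrivially, so $\bigoplus V_i$ is faithful. Thus $\ed(P;p)\le\sum n_i$. Dimensions of irreducible representations are powers of $p$, so the minimality of $n_i$ gives the following.
\begin{itemize}
\item[$(*)$] If $C$ acts on an irreducible representation $V$ by $\prod_r\chi_r^{a_r}$, and $p\nmid a_i$, then $n_i$ divides $\dim V$.
\end{itemize}
Put $y_i=c_1(\chi_i)\in H^2(BC)$. These classes generate a polynomial subring of $H^*(BC)$.

Use $(\chi_1,\dots,\chi_s)$ to identify $C$ with $\mu_p^s\subset\TT=(S^1)^s$. Let $\tilde P=(P\times\TT)/C$, with $C$ embedded antidiagonally. This compact Lie group is generated by $P$ and the central torus $\TT$, and $P\cap\TT=C$.

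Let $\hMU$ be $p$-completed complex cobordism. For a finite complex $S$, the group $\hMU{}^j(S)=MU^j(S)\otimes\Z_p$ is a finitely generated $\Z_p$-module. Hence there are no $\lim^1$ terms, and for a complex of finite type $\hMU{}^j$ is the inverse limit over finite subcomplexes.
\end{para}

\begin{lemma}\label{l:lift}
The restriction $\hMU{}^*(B\tilde P)\to\hMU{}^*(BP)$ is surjective.
\end{lemma}

\begin{proof}
Let $S$ be a connected finite complex, and put $\mathcal M=\hMU{}^*(S)$. Then $\hMU{}^*(S\times BS^1)$ is the graded power series ring $\mathcal M[[t]]$. Write $+_F$ for the formal group law and $[p](t)$ for its $p$-series. We claim that for $x\in\hMU{}^2(S)$, multiplication by $x+_F[p](t)$ is injective on $\mathcal M[[t]]$.

Landweber's filtration theorem and his classification of invariant prime ideals \cite{La1,La2} show that $\mathcal M$ has a finite filtration whose quotients are shifts of the rings $\hMU{}^*/(v_0,\dots,v_{n-1})$, with $n\ge0$. Here $v_n$ is the coefficient of $t^{p^n}$ in $[p](t)$. These rings are integral domains in which $v_n\ne0$. So $[p](t)$ acts injectively on $\mathcal M[[t]]$. Now $x+_F[p](t)$ differs from $[p](t)$ by a multiple of the nilpotent element $x$. It therefore divides a power of $[p](t)$, and the claim follows.

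Let $P_i\subset\tilde P$ be generated by $P$ and the first $i$ circles of $\TT$. Then $P_{i-1}$ is the kernel of a character $\theta\colon P_i\to S^1$ which restricts to $z\mapsto z^p$ on the $i$th circle. So $BP_{i-1}\to BP_i$ is a circle bundle with Euler class $x=c_1(\theta)$. By the Gysin sequence it suffices to show that $x$ acts injectively on $\hMU{}^*(BP_i)$.

Suppose $x\alpha=0$. Multiplication by the $i$th circle gives a map $\mu\colon BP_i\times BS^1\to BP_i$, and $\mu^*x=x+_F[p](t)$. By the claim, $\mu^*\alpha$ vanishes on $S\times BS^1$ for every connected finite subcomplex $S\subset BP_i$. Setting $t=0$ gives $\alpha|_S=0$ for all such $S$. Hence $\alpha=0$.
\end{proof}

\begin{prop}\label{p:center}
The image of $\hMU{}^{2a}(BP)\to H^{2a}(BC)$ is contained in the subring $\F_p[y_1^{n_1},\dots,y_s^{n_s}]$.
\end{prop}

\begin{proof}
By Lemma~\ref{l:lift} we may start with a class $\alpha\in\hMU{}^{2a}(B\tilde P)$. Let $z_1,\dots,z_s$ be the coordinate characters of $\TT$, and put $t_i=c_1(z_i)$. In multi-index notation,
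\[
\alpha|_{B\TT}=\sum_{|j|\ge a}b_jt^j,\qquad b_j\in\hMU{}^{2a-2|j|}.
\]
For $|j|=a$ we have $b_j\in\Z_p$, and the image of $\alpha$ in $H^{2a}(BC)$ is $\sum_{|j|=a}b_jy^j$. Fix $j$ with $|j|=a$ and $b_j$ a unit, and fix $i$. We must show that $n_i$ divides $j_i$. We may assume $n_i>1$ and $j_i>0$.

Apply the map from cobordism to $p$-adic $K$-theory which sends $c_1(L)$ to $L-1$. The image of $\alpha|_{B\TT}$ is a series $f\in\Z_p[[z_1-1,\dots,z_s-1]]$. It has no terms of degree less than $a$, and its coefficient of $(z-1)^j$ is $b_j$. By the Atiyah--Segal completion theorem \cite{AS}, the representation ring of $\tilde P$ has dense image in the $p$-adic $K$-theory of $B\tilde P$. So $f$ is a limit of restrictions to $\TT$ of virtual characters of $\tilde P$.

An irreducible representation $V$ of $\tilde P$ remains irreducible on $P$, and its character on $\TT$ has the form $(\dim V)\prod_rz_r^{a_r}$. By $(*)$, either $p\mid a_i$ or $n_i\mid\dim V$. Thus, modulo $n_i$, this character is a power series in $z_i^p-1$ and the $z_r-1$ with $r\ne i$. Such series form a compact subring, so the same holds for $f$.

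Write $z=z_i$, and take the coefficient of $\prod_{r\ne i}(z_r-1)^{j_r}$ in $f$. We obtain an identity in $(\Z/n_i)[[z-1]]$,
\[
b_j(z-1)^{j_i}+(\text{higher terms})=Q(z^p-1),
\]
for some power series $Q$. The left side is a unit times $(z-1)^{j_i}$, so $Q$ is nonzero modulo $p$. By Weierstrass preparation, $Q$ is a unit times a distinguished polynomial $Q_0$. Then $Q_0(z^p-1)$ is a distinguished polynomial in $z-1$. Uniqueness in Weierstrass preparation gives
\[
(z-1)^{j_i}=Q_0(z^p-1)\quad\text{in }(\Z/n_i)[z].
\]
The coefficient of $z$ is $\pm j_i$ on the left and $0$ on the right.
\end{proof}

\begin{para}\label{p:trunc}
For $c\ge1$ let $\E_c=\tau_{\le c}(MU/p^c)$ be the Postnikov truncation. There are maps of $MU$-modules $MU\to\E_c\to H\F_p$. Each $\E_c$ is a spectrum of the kind considered in Lemma~\ref{l:ghost}(2), and the homotopy limit of the $\E_c$ is $\hMU$.

The groups $\E_c^{2a}(BP)$ are finite, and $\hMU{}^{2a}(BP)$ surjects onto their inverse limit. An inverse limit of nonempty finite sets is nonempty. So an element of the finite group $H^{2a}(BC)$ which comes from $\E_c^{2a}(BP)$ for every $c$ also comes from $\hMU{}^{2a}(BP)$. By Proposition~\ref{p:center} we can therefore fix $c$, depending only on $P$, such that $\E=\E_c$ satisfies
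\begin{equation}\label{eq:image}
\operatorname{im}\bigl(\E^{2a}(BP)\to H^{2a}(BC)\bigr)\subset\F_p[y_1^{n_1},\dots,y_s^{n_s}]
\quad\text{for } a\le\textstyle\sum n_i.
\end{equation}
\end{para}

\subsection{Essential dimension}

\begin{prop}\label{p:point}
Let $Y$ be a smooth connected projective variety of dimension $e$ with a faithful $P$-action, admitting $P$-equivariant morphisms $f_i\colon Y\to\Pb(V_i)$ for $1\le i\le s$. Suppose that some $\xi\in\E^{2e}(Y_{hP})$ has nonzero image in $H^{2e}(Y)$. Then $e\ge\sum n_i$.
\end{prop}

\begin{proof}
The bundle $Y_{hP}\to BP$ has compact complex fibers. So it has a Gysin map $\int_Y$ in the cohomology defined by any $MU$-module, compatible with module maps and with restriction to $C$. Let $\bar\xi\in H^{2e}(Y_{hC})$ be the image of $\xi$, and define
\[
\phi\colon H^*(Y_{hC})\to H^*(BC),\qquad \phi(\alpha)=\int_Y\alpha\,\bar\xi .
\]
This map is $H^*(BC)$-linear and preserves degrees, and $\phi(1)\in\F_p^\times$.

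Let $u_i\in H^2(Y_{hC})$ be the first Chern class of $f_i^*\OO(-1)$. This line bundle is $P$-equivariant, so $u_i$ comes from $MU^2(Y_{hP})$. Hence $\phi(u^j)$ comes from $\E^{2|j|}(BP)$. By \eqref{eq:image}, for $0<|j|\le\sum n_i$ it lies in the ideal
\[
I=(y_1^{n_1},\dots,y_s^{n_s})\subset\F_p[y_1,\dots,y_s].
\]
Put $\eta=\prod_i(u_i-y_i)^{n_i-1}$. Expanding the product, we find that $\phi(\eta)$ is a polynomial in the $y_i$ with
\[
\phi(\eta)\equiv\pm\,\phi(1)\prod_iy_i^{n_i-1}\not\equiv0\pmod I.
\]
In particular, no nonzero polynomial in the $y_i$ annihilates $\eta$.

The localization theorem \cite[\S4]{Qu} says that the kernel of restriction from $H^*(Y_{hC})$ to $H^*(Y^C\times BC)$ is annihilated by a power of $\prod_{\chi\ne1}c_1(\chi)$, the product being over characters of $C$. So $\eta$ is nonzero on $S\times BC$ for some component $S$ of the fixed locus $Y^C$.

The group $C$ acts on $f_i^*\OO(-1)|_S$ by $\chi_i$. Therefore the restriction of $u_i-y_i$ to $S\times BC$ is pulled back from $H^2(S)$. It follows that $\dim S\ge\sum(n_i-1)$. On the other hand $C$ acts faithfully on the normal space at a point of $S$, so $S$ has codimension at least $s$. Adding the two inequalities gives $e\ge\sum n_i$.
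\end{proof}

\begin{proof}[Proof of Theorem~\ref{it:top}]
By \ref{p:ed}(1) we may assume $G=P$. Let $\lambda$ be the number of layers of $\E=\E_c$, and put $d=\lambda(c+2\sum n_i)$. Let $X$ be as in the theorem, and let $e\le\sum n_i$ be the essential dimension at $p$ of $X\to X/P$.

Since $P$ is a $p$-group, the generic fiber of this cover stays connected over any extension of degree prime to $p$. So there are irreducible $P$-varieties $X'$ and $Y$ and equivariant rational maps $X\dashleftarrow X'\dashrightarrow Y$ with the following properties: the first map is generically finite of degree $\delta$ prime to $p$, and $Y$ is faithful of dimension $e$.

By Hilbert's Theorem 90 we have $(\CC(Y)\otimes V_i)^P\ne0$. This gives equivariant rational maps $Y\dashrightarrow\Pb(V_i)$. By equivariant resolution of singularities we may assume that $Y$ is smooth and projective, that $X'$ is smooth and proper over $X$, and that all these maps are morphisms.

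The group $P$ acts freely on $X'$ and on $X\times Y$. Thus $X'/P\to(X\times Y)/P$ is a proper map of complex manifolds whose dimensions differ by $e$. It defines a class
\[
\gamma\in MU^{2e}\bigl((X\times Y)_{hP}\bigr).
\]
For general $x\in X$, the restriction of $\gamma$ to $\{x\}\times Y$ is the class of $\delta$ points. As $X$ is connected, this holds for every $x$.

Let $X_0\to\cdots\to X_d=X$ be as in Definition~\ref{d:depth}. Apply Lemma~\ref{l:ghost}(2) to the fibrations $(X_i\times Y)_{hP}\to Y_{hP}$. It shows that the image of $\gamma$ in $\E^{2e}((X_0\times Y)_{hP})$ comes from a class $\xi\in\E^{2e}(Y_{hP})$. Restricting to $\{x_0\}\times Y$ for a point $x_0\in X_0$, we see that $\xi$ has image $\delta\ne0$ in $H^{2e}(Y)=\F_p$. Proposition~\ref{p:point} now gives $e\ge\sum n_i\ge\ed(P;p)$.
\end{proof}

\section{Congruence covers of arbitrary level}\label{s:level}

\subsection{Cohomology of congruence subgroups}

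\begin{para}
Let $\Gamma_g(L)\subset\Sp_{2g}(\Z)$ be the principal congruence subgroup of level $L\ge3$. Then $\A_{g,L}$ is the quotient of the Siegel upper half space by $\Gamma_g(L)$, and is a classifying space for this group. We embed $\Sp_{2g}$ in $\Sp_{2g+2}$ as the subgroup fixing a pair of basis vectors $e,f$ with $\langle e,f\rangle=1$. Fix $d\ge1$ and put $L'=p^{d+1}L$.
\end{para}

\begin{lemma}\label{l:conj}
Let $\alpha\in H^i(\Gamma_{g+1}(L))$ with $i\le d$, and let $\sigma\in\Sp_{2g+2}(\Z)$ act by conjugation. Then $\sigma^*\alpha$ and $\alpha$ have the same restriction to $\Gamma_g(L')$.
\end{lemma}

\begin{proof}
Let $J\subset\Sp_{2g+2}(\Z)$ be the Heisenberg group of transformations
\[
e\mapsto e,\qquad w\mapsto w+\langle v,w\rangle e\quad(w\in\Z^{2g}),\qquad f\mapsto f+v+ce,
\]
with $v\in\Z^{2g}$ and $c\in\Z$. Its group law is $(v,c)(v',c')=(v+v',\,c+c'+\langle v,v'\rangle)$. The group $\Sp_{2g+2}(\Z)$ is generated by $J$ and the opposite Heisenberg group, obtained by replacing $(e,f)$ with $(f,-e)$. The elements $\sigma$ for which the lemma holds for all $\alpha$ form a subgroup. By symmetry it suffices to treat $\sigma\in J$.

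Put $J(a)=J\cap\Gamma_{g+1}(a)$, and suppose $p\mid a$. Then $c/a$ and the coordinates of $v/a$, taken modulo $p$, are homomorphisms $J(a)\to\F_p$. They generate the ring $H^*(J(a))$, by the Leray--Hirsch theorem for the circle bundle $BJ(a)\to B(a\Z^{2g})$. They all vanish on $J(pa)$. So restriction from $J(a)$ to $J(pa)$ is zero in positive degrees.

Apply Lemma~\ref{l:ghost}(1), over the base $B\Gamma_g(L')$, to the chain
\[
\Gamma_g(L')\ltimes J(p^{d+1}L)\subset\cdots\subset\Gamma_g(L')\ltimes J(pL)
\]
of subgroups of $\Gamma_{g+1}(L)$. It shows that the restriction of $\alpha$ to $\Gamma_g(L')\ltimes J(L')$ is pulled back from the quotient $\Gamma_g(L')$. The maps $\gamma\mapsto\gamma$ and $\gamma\mapsto\sigma\gamma\sigma^{-1}$ are both sections of the projection to this quotient. Hence they pull $\alpha$ back to the same class.
\end{proof}

\begin{prop}\label{p:diag}
Let $q>d$ be a power of $p$. The block diagonal homomorphism
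\[
\Gamma_g(L')\to\Gamma_{qg+1}(L),\qquad\gamma\mapsto(\gamma,\dots,\gamma,1),
\]
induces zero on $H^i$ for $0<i\le d$.
\end{prop}

\begin{proof}
Let $\alpha\in H^i(\Gamma_{qg+1}(L))$, and let $w\in H^*(\Gamma_g(L'))^{\otimes q}$ be its restriction to $\Gamma_g(L')^q$. By Lemma~\ref{l:conj}, $w$ is invariant under the cyclic permutation $\sigma$ of the $q$ blocks. We must show that $\Delta^*w=0$, where $\Delta$ is the diagonal.

Choose a homogeneous basis of $H^*(\Gamma_g(L'))$. Then $\sigma$ permutes the lines spanned by tensor products of basis elements. A fixed line has degree divisible by $q$. As $0<i<q$, every orbit of lines in degree $i$ has size divisible by $p$. The component of $w$ along an orbit of size $a$ has the form $w_1+\sigma^*w_1+\dots+(\sigma^*)^{a-1}w_1$. Since $\sigma\Delta=\Delta$, its pullback under $\Delta$ is $a\,\Delta^*w_1=0$.
\end{proof}

\subsection{Depth of Siegel modular varieties}

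\begin{proof}[Proof of Theorem~\ref{it:all}]
If $p\nmid|G|$, both sides are zero. For each $p$ dividing $|G|$, take $d$ from Theorem~\ref{it:top} and a power $q>d$ of $p$. Let $m_0$ be the product of the resulting integers $q^d$. Now fix such a prime $p$.

Regard $\rho$ as a homomorphism to $\Sp_{2h}(\widehat\Z)$ whose components at primes not dividing $M$ are trivial. Define $\rho_i\colon G\to\Sp_{2g_i}(\widehat\Z)$ by
\[
\rho_0=\rho^{\oplus m/q^d},\qquad\rho_{i+1}=\rho_i^{\oplus q}\oplus\mathbf 1,
\]
where $\mathbf 1$ is the trivial representation on a hyperbolic plane. Then $\rho_d$ is the sum of $\rho^{\oplus m}$ and a trivial representation, and
\[
g_d=mh+\frac{q^d-1}{q-1}\le g.
\]

For $0\le i\le d$, put $L_i=p^{(d+1)(d-i)}MN$ and $X_i=\A_{g_i,L_i}$. Let $G$ act on $X_i$ through the reduction of $\rho_i$ modulo $L_i$. Choose an elliptic curve $E$ with a level $L_0$ structure. The maps
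\[
X_i\to X_{i+1},\qquad A\mapsto A^q\times E,
\]
are $G$-equivariant. By Proposition~\ref{p:diag} they induce zero on $H^j$ for $0<j\le d$. Compose the last of them with the $G$-map $X_d\to\A_{g,MN}$ given by $A\mapsto A\times E^{g-g_d}$. This shows that $\A_{g,MN}$ has $p$-depth at least $d$.

Since $N\ge3$ and $\rho$ is injective modulo $M$, the group $G$ acts freely on $\A_{g,MN}$. Theorem~\ref{it:top} completes the proof.
\end{proof}

\begin{rem}\label{r:explicit}
The only inexplicit step is the choice of $c$ in \ref{p:trunc}. It can be avoided if $G$ contains an elementary abelian $p$-group of rank $r=\ed(G;p)$, as $S_n$ does with $r=\lfloor n/p\rfloor$. Run the argument with $P$ equal to that subgroup. All $n_i$ are then $1$, so the class $\eta$ in Proposition~\ref{p:point} is $1$ and \eqref{eq:image} is not needed. We may take $\E=H\F_p$ and $d=2r$. Thus the conclusion of Theorem~\ref{it:all} at $p$ holds whenever $q^{2r}$ divides $m$, where $q$ is the least power of $p$ greater than $2r$.
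\end{rem}

\end{document}
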